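\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\BA}{\mathbb A}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\bE}{\mathbf E}
\newcommand{\bF}{\mathbf F}
\newcommand{\bU}{\mathbf U}
\newcommand{\bV}{\mathbf V}
\newcommand{\CB}{\mathcal B}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CO}{\mathcal O}
\newcommand{\CP}{\mathcal P}
\newcommand{\CQ}{\mathcal Q}
\newcommand{\CR}{\mathcal R}
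\newcommand{\CS}{\mathcal S}
\newcommand{\CZ}{\mathcal Z}
\newcommand{\Fm}{\mathfrak m}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\rU}{\mathrm U}
\DeclareMathOperator{\Den}{Den}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sw}{Sw}

\title[Densities and conductors]{On local representation densities of hermitian forms and conductors of special cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove a Siegel--Weil formula for conductors. At an odd inert prime, Bloch's conductor of a special cycle on a compact unitary Shimura variety is a non-central derivative of a representation density. The formula holds in every codimension, under a rank condition which makes the cycle flat.
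\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In \cite{KR1} and \cite{KR2}, Kudla and Rapoport predicted that the intersection number of $n$ special divisors on a unitary Shimura variety of signature $(n-1,1)$ is the central derivative of a representation density. Li and Zhang proved this in \cite{LZ}. Cho extended the prediction to minuscule parahoric levels \cite{Cho1} and rewrote its analytic side as a weighted count of lattices \cite{Cho2}. After the partial results of \cite{CHZ}, Luo proved the resulting formula for $\CZ$-cycles \cite{Luo}. Iwahori levels and Hecke translates are studied in \cite{CHLZ} and \cite{How2}.

These results concern $n$ divisors. If we take $r<n$ divisors, then the cycle has a nonempty generic fiber, and there is no intersection number at a prime. The degree of the cycle is given by the value of the density at a non-central point. The derivative at that point is usually compared with the Arakelov height, which is a global invariant; see \cite{KRY} and \cite{BH}. For $r=n-1$, Chen obtained a local identity by studying the change of the Faltings height under isogenies \cite{Che}.

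In this paper, we show that the non-central derivative has a local and intrinsic meaning: it is the conductor of the special cycle. We now give the precise statement.

Let $p$ be an odd prime and let $F$ be an unramified extension of $\BQ_p$ whose residue field has $q$ elements. Let $E/F$ be the unramified quadratic extension, and let $W$ be the ring of integers of the completed maximal unramified extension of $E$. Let $Z$ be a proper flat local complete intersection over $W$ of absolute dimension $m$, with smooth generic fiber. Following Bloch \cite{Blo}, its \emph{conductor} is the degree of a Chern class localized in the special fiber:
\[
\cond(Z):=\deg c_m^{\loc}(\Omega^1_{Z/W}).
\]
For $m=1$, this is the valuation of the discriminant. For regular $Z$, Bloch's conductor conjecture identifies it with the Artin conductor:
\begin{equation}\label{eq:bloch}
(-1)^{m-1}\cond(Z)=\chi(Z_{\bar\eta})-\chi(Z_s)+\sum_i(-1)^i\Sw H^i(Z_{\bar\eta},\BQ_\ell).
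\end{equation}
This is known for $m\le2$ \cite{Blo} and in many other cases \cite{KS}. We do not use it.

Let $\CS$ be the smooth model over $W$ of a compact unitary Shimura variety of signature $(n-1,1)$, as in Section \ref{sec:cycles}. A special cycle $\CZ(L)\to\CS$ of codimension $r<n$ is indexed by an integral hermitian $O_E$-lattice $L$ of rank $r$ and by data away from $p$. Put $m=n-r$. We write $\val(L)$ for the length of $L^\vee/L$, and $t(L)$ for its minimal number of generators. Let $\Den(X,L)$ be the normalized density polynomial, and put $\partial=X\frac{d}{dX}$. The degree of the generic fiber is given by Siegel's formula
\[
\deg\CZ(L)=(-1)^{(m+1)\val(L)}\,\delta\cdot\Den((-q)^m,L),
\]
where $\delta>0$ is a volume which does not change when $L$ varies in $L\otimes E$.

\begin{theorem}[Theorem \ref{thm:main}]\label{thm:intro}
Assume that $t(L)\le m$. Then $\CZ(L)$ is a flat local complete intersection over $W$, and
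\begin{align*}
\cond(\CZ(L))&=(-1)^{(m+1)\val(L)}\,\delta\cdot(\partial\Den)((-q)^m,L)\\
&=\delta\sum_{L\subset L'\subset L'^\vee}\mu^*(L')\Bigl(\val(L')+\sum_{i=0}^{t(L')-1}\frac1{(-q)^{m-i}-1}\Bigr),
\end{align*}
where $\mu^*(L')=q^{m\val(L')}\prod_{i=0}^{t(L')-1}(1-(-q)^{i-m})$.
\end{theorem}

The assumption holds for every $L$ if $2r\le n$, and it puts no bound on $\val(L)$. At $m=0$, the first formula takes the form of the Kudla--Rapoport conjecture. We do not prove the formula for $t(L)>m$, where vertical components occur; see Remark \ref{rem:derived}.

The case $r=1$ gives the conductors of Shimura varieties with arbitrarily deep level. Let $\CP_a=\CZ(L)-\CZ(p^{-1}L)$ be the difference divisor, where $a=\val(L)$. It is regular (\cite{Ter}, \cite{Zhu}). Its generic fiber is a union of Shimura varieties of signature $(n-2,1)$, whose level is the discriminant kernel of a lattice with discriminant group $O_E/p^a$.

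\begin{corollary}[Corollary \ref{cor:diff}]\label{cor:intro}
Put $Q=q^{n-1}$ and $\epsilon=(-1)^n$. For $a\ge2$, we have
\[
\cond(\CP_a)=\delta\Bigl(aQ^a+\epsilon(a-1)Q^{a-1}-n\,\frac{Q^{a-1}-\epsilon^{a-1}}{Q-\epsilon}\Bigr).
\]
\end{corollary}

Our proof does not describe the singularities of $\CZ(L)$, except in one basic case. It uses neither the Kudla--Rapoport formula nor Borcherds products. We regard the conductor per unit of degree as a function on self-dual lattices. A Hecke correspondence shows that its Laplacian is constant, and the Hodge--Tate map determines it up to a bounded function. The derivative of the density has the same two properties. The difference is therefore a bounded harmonic function, and we show that its boundary values vanish.

The use of a Hecke correspondence is modeled on Autissier's formula for the average Faltings height of a Hecke orbit \cite{Aut}. Lemma \ref{lem:eichler} is a form of Eichler's commutation relation, and Lemma \ref{lem:poisson} is the $p$-adic form of Furstenberg's Poisson formula \cite{Fur}. We include proofs of both lemmas.

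\section{Representation densities and special cycles}

This section collects the definitions and the basic properties of the two sides of Theorem \ref{thm:intro}.

\subsection{Representation densities}\label{sec:densities}

Let $V$ be a hermitian space over $E$ of dimension $n$ with a self-dual lattice $\Lambda_0$. Let $U$ be a hermitian space of dimension $r$, where $1\le r<n$, and put $m=n-r$. We write $\CR$ for the set of integral lattices of rank $r$ in $U$.

Let $\alpha(A,B)$ be the usual representation density. For $L\in\CR$ with hermitian matrix $B$, the polynomial $\Den(X,L)$ is defined by
\[
\Den((-q)^{-k},L)=\alpha(1_{r+k},B)/\alpha(1_{r+k},1_r),\qquad k\ge0.
\]
We need the Cho--Yamauchi formula (\cite{CY}, \cite[Theorem 3.5.1]{LZ}) and the functional equation \cite[(3.2.0.2)]{LZ}:
\begin{gather}
\Den(X,L)=\sum_{L\subset L'\in\CR}X^{2l(L'/L)}\,\Fm(t(L');X),\label{eq:CY}\\
\Den(X,L)=(-X)^{\val(L)}\Den(X^{-1},L).\label{eq:FE}
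\end{gather}
Here $l$ is the length over $O_E$, and $\Fm(a;X)=\prod_{i=0}^{a-1}(1-(-q)^iX)$.

\begin{definition}
Put $X_0=(-q)^{-m}$. For $L\in\CR$, we define
\begin{align*}
\mu(L)&=q^{m\val(L)}\Den(X_0,L),\\
\mu^*(L)&=q^{m\val(L)}\Fm(t(L);X_0),\\
\nu(L)&=q^{m\val(L)}\bigl(\tfrac12\val(L)\Den(X_0,L)-(\partial\Den)(X_0,L)\bigr).
\end{align*}
These functions are zero on nonintegral lattices.
\end{definition}

By \eqref{eq:CY}, we have $\mu(L)=\sum_{L'\supset L}\mu^*(L')$. The group $\rU(V)$ acts transitively on the isometric embeddings $x:U\to V$. Densities are volumes for the gauge measure on this space, and a change of basis $g$ of $U$ multiplies that measure by $|\det g|_E^m$. Hence there is an invariant measure such that
\begin{equation}\label{eq:vol}
\vol\{x\mid x(L)\subset\Lambda_0\}=\mu(L),\qquad \vol\{x\mid x^{-1}(\Lambda_0)=L\}=\mu^*(L).
\end{equation}

\subsection{Special cycles}\label{sec:cycles}

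Let $\bE/\bF$ be a CM extension with $\bF\ne\BQ$, such that $p$ remains prime in $\bE$. We take $E=\bE_p$ and $F=\bF_p$, and we identify complex and $p$-adic embeddings of $\bE$. Fix a CM type $\Phi$ and $\tau\in\Phi$. Let $\bV$ be a hermitian space over $\bE$ which has signature $(n-1,1)$ at $\tau$, is positive definite at the other real places, and satisfies $\bV_p=V$. Let $K^p\subset\rU(\bV)(\BA_f^p)$ be a neat compact open subgroup.

Fix an abelian scheme $A_0$ over $W$ with complex multiplication by $O_{\bE}$ and a compatible polarization of degree prime to $p$, such that $\Lie(A_0)_\varphi=0$ for $\varphi\in\Phi$. Let $\CS$ be the moduli space over $W$ of the following data, up to isogeny prime to $p$:
\begin{enumerate}
\item an abelian scheme $A$ of dimension $n[\bF:\BQ]$ with an action of $O_{\bE}\otimes\BZ_{(p)}$ and a compatible polarization of degree prime to $p$, such that $\Lie(A)_\varphi$ has rank $1$ for $\varphi=\tau$ and rank $0$ for the other $\varphi\in\Phi$;
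\item a $K^p$-orbit of isometries $\Hom_{\bE}(V^pA_0,V^pA)\simeq\bV(\BA_f^p)$.
\end{enumerate}
This is the fiber over $A_0$ of the model of \cite[Section 4]{RSZ}. It is smooth and projective of relative dimension $n-1$. Its generic fiber is the Shimura variety of $\rU(\bV)$ of level $K^p\rU(\Lambda_0)$.

We trivialize $H_1^{\dR}(A_0)_\tau$, and we write the Hodge filtration as
\[
0\to\CF\to H_1^{\dR}(A)_\tau\to\omega^{-1}\to0.
\]
Thus $\CF$ has rank $n-1$, and $\Omega^1_{\CS/W}\simeq\CF\otimes\omega$ by Kodaira--Spencer. The line bundle $\omega$ is ample on the generic fiber. The middle term carries a flat connection, so $c_j(\CF)=c_1(\omega)^j$ in rational cohomology. For an $m$-dimensional cycle $\gamma$ over $\CS$, we put
\[
\deg\gamma=\int_{\gamma_\eta}c_1(\omega)^{m-1}=\int_{\gamma_\eta}c_{m-1}(\CF).
\]

\begin{definition}
Let $\bU$ be a totally positive definite hermitian space over $\bE$ with $\bU_p=U$. Let $\Xi$ be a nonempty compact open $K^p$-stable set of isometric embeddings $\bU(\BA_f^p)\to\bV(\BA_f^p)$. For $L\in\CR$, the special cycle $\CZ(L)$ parametrizes points of $\CS$ together with an isometric embedding $x:\bU\to\Hom_{O_{\bE}}(A_0,A)\otimes\BQ$ such that $x(L\cap\bU)$ is $p$-integral and the realization of $x$ away from $p$ lies in $\Xi$.
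\end{definition}

The map $\CZ(L)\to\CS$ is finite and unramified \cite{KR2}. A basis of $L\cap\bU$ gives a homomorphism $A_0^r\to A$ and its adjoint. They induce maps
\[
\CO^r\xrightarrow{\ x\ }\CF\xrightarrow{\ x^*\ }\CO^r
\]
on $\CZ(L)$, whose composite is the hermitian matrix of $L$. In particular, $x$ is split injective on the generic fiber.

By Grothendieck--Messing theory, the only obstruction to lifting a homomorphism $A_0\to A$ along a square-zero thickening is the image of its crystalline realization in $\omega^{-1}$ (compare \cite{How1}). Hence $\CZ(L)$ is \'etale locally cut out in $\CS$ by $r$ equations, and its conormal sheaf is a quotient of $\omega^{\oplus r}$. The derivative of the obstruction is the Kodaira--Spencer map applied to $x$, so we have an exact sequence
\begin{equation}\label{eq:conormal}
\omega^{\oplus r}\xrightarrow{\ x\otimes1\ }\CF\otimes\omega\to\Omega^1_{\CZ(L)/W}\to0.
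\end{equation}
Thus $\CZ(L)$ is smooth of relative dimension $m-1$ wherever $x$ is split injective.

\begin{lemma}\label{lem:flat}
If $t(L)\le m$, then $\CZ(L)$ is a flat local complete intersection over $W$ of pure dimension $m$.
\end{lemma}

\begin{proof}
Since $\CZ(L)$ is locally defined by $r$ equations, it suffices to show that its special fiber has dimension at most $m-1$.

The supersingular part is uniformized by a union of Bruhat--Tits strata. These are indexed by the vertex lattices $\Lambda\supset x(L)$, and they have dimension $(t(\Lambda)-1)/2$ (\cite{VW}, \cite[Section 4]{KR1}). Such a $\Lambda$ has a self-dual summand of rank $r-t(L)$. Hence $t(\Lambda)\le m+t(L)\le2m$, which gives the bound.

Let $\Gamma$ be a component of the special fiber which is not contained in the supersingular locus. Let $L'$ be the largest lattice with $\Gamma\subset\CZ(L')$, and let $z$ be a general closed point of $\Gamma$. Let $M$ be the $\tau$-component of the $\Hom$ of the Dieudonn\'e modules of $A_0$ and $A_z$, and let $\phi$ be the $[E:\BQ_p]$-th power of Frobenius. Then $x(L')$ is saturated in
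\[
\Hom_{O_E}(A_0[p^\infty],A_z[p^\infty])=M^{\phi=1}.
\]
The Hodge slopes of $(M,\phi)$ are bounded by $(-1,0,\dots,0,1)$, and the Newton slopes are not all zero. Therefore the negative Newton slopes add up to $-1$, and both ends of the part of slope zero lie on the Hodge polygon. By the Hodge--Newton decomposition \cite[Theorem 1.6.1]{Kat}, $M^{\phi=1}\otimes_{O_E}W$ is a direct summand of $M$. So $\CZ(L')$ is smooth at $z$, and $\dim\Gamma\le m-1$.
\end{proof}

At a geometric point of the generic fiber, $\Lambda=\Hom_{O_E}(T_pA_0,T_pA)$ is a self-dual lattice. Let $\CP(L)\subset\CZ(L)$ be the closure of the part of the generic fiber where $x^{-1}(\Lambda)=L$. If $t(L)\le m$, then Lemma \ref{lem:flat} gives
\begin{equation}\label{eq:prim}
[\CZ(L)]=\sum_{L\subset L'\in\CR}[\CP(L')].
\end{equation}

Choose an embedding $\bU\subset\bV$. By complex uniformization, the generic fiber of $\CZ(L)$ is a disjoint union of Shimura varieties for $\rU(\bU^\perp)$. They are indexed by the orbits of $K^p\rU(\Lambda_0)$ on $\Xi\times\{x\mid x(L)\subset\Lambda_0\}$, and their levels are the stabilizers. The degree of each one is proportional to the volume of its orbit. By \eqref{eq:vol}, there is a constant $\delta>0$, independent of $L$, such that
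\begin{equation}\label{eq:deg}
\deg\CZ(L)=\delta\mu(L),\qquad\deg\CP(L)=\delta\mu^*(L).
\end{equation}

\subsection{Conductors}

We recall localized Chern classes from \cite[Section 1]{Blo} and \cite[Section 2.3]{KS}. Let $S$ be a proper $W$-scheme. Let $\CK$ be a bounded complex of vector bundles on $S$ which, on the generic fiber, is a resolution of a vector bundle of rank $e$. For $j>e$, the graph construction gives a bivariant class
\[
c_j^{\loc}(\CK):\mathrm{CH}_i(S)\to\mathrm{CH}_{i-j}(S_s)
\]
which refines $c_j(\CK)$. We use the following properties.
\begin{enumerate}
\item The Whitney formula holds for an exact triangle in which one term has $e=0$. Each product in the formula contains a localized factor.
\item For an effective vertical Cartier divisor $D$, the total classes of $[\CO\to\CO(D)]$ and $[\CO(-D)\to\CO]$ are $1+D$ and $(1-D)^{-1}$.
\item The class $c^{\loc}_{e+1}(\CK)$ does not change if $\CK$ is tensored with a line bundle. Indeed, this holds for $c_{e+1}$ of the virtual bundle of rank $e$ in the graph construction.
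\end{enumerate}
Let $[s]$ be the divisor of $p$. Its product with any other localized class of positive degree is zero. By (1) and (2), a constant matrix whose determinant has valuation $v$ defines a complex with total class $1+v[s]$.

\begin{definition}
For an $m$-dimensional cycle $\gamma$ on $\CZ(L)$, we put
\[
b_L(\gamma)=\deg\bigl(c_m^{\loc}([\CO^r\xrightarrow{x}\CF])\cap\gamma\bigr),\qquad b(\gamma)=b_L(\gamma)-\tfrac12\val(L)\deg\gamma.
\]
\end{definition}

If $L\subset L'$ and $\gamma$ lies on $\CZ(L')$, then $b_L(\gamma)=b_{L'}(\gamma)+l(L'/L)\deg\gamma$ by the Whitney formula. Hence $b(\gamma)$ does not depend on $L$. If $t(L)\le m$, then the first map in \eqref{eq:conormal} is injective by flatness, and (3) gives
\begin{equation}\label{eq:condb}
\cond(\CZ(L))=b_L(\CZ(L))=b(\CZ(L))+\tfrac12\val(L)\deg\CZ(L).
\end{equation}

\section{Harmonic functions on lattices}\label{sec:harmonic}

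In this section, we assume that $r\le m$, and we fix an embedding $U\subset V$. Then $\mu^*(L)>0$ for all $L\in\CR$, so every $L\in\CR$ has the form $\Lambda\cap U$ with $\Lambda$ self-dual. Our aim is to characterize the derivative of the density.

\subsection{Neighbors and derivatives of densities}

Two self-dual lattices in $V$ are \emph{neighbors}, written $\Lambda\sim\Lambda'$, if $\Lambda/(\Lambda\cap\Lambda')$ has length one. The resulting graph is connected. The intersection $\Lambda\cap\Lambda'$ is the preimage of the hyperplane orthogonal to an isotropic line in $\Lambda/p\Lambda$, and each isotropic line gives $q$ neighbors.

A hermitian space over $O_E/p$ of dimension $d$, with radical of dimension $d_0$, has $q^{2d-1}+(1-q^{-1})(-q)^{d+d_0}$ isotropic vectors, including zero. So the number of neighbors of $\Lambda$ is
\[
N=\frac{q^{2n}+(q-1)(-q)^n-q}{q^2-1}.
\]

For a lattice $M\subset U$, we let $M_-$ run over the sublattices of colength one, and $M_+$ over the overlattices of colength one. We put $1_\Lambda(M)=1$ if $M\subset\Lambda$, and $1_\Lambda(M)=0$ otherwise. For a function $h$ on lattices in $U$ and $M\in\CR$, we define
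\begin{multline*}
(T_mh)(M)=\sum_{M_-}h(M_-)+q^{2m}\sum_{M_+}h(M_+)\\
+\Bigl(\frac{(-q)^{m+t(M)}}{q+1}+\frac{q^{2m}-q^{2r}-q+1}{q^2-1}\Bigr)h(M).
\end{multline*}

\begin{lemma}\label{lem:eichler}
For $M\in\CR$ and a self-dual lattice $\Lambda$, we have
\[
\sum_{\Lambda'\sim\Lambda}1_{\Lambda'}(M)=(T_m1_\Lambda)(M).
\]
\end{lemma}

\begin{proof}
Assume that $M\not\subset\Lambda$. Both sides vanish unless $M/(M\cap\Lambda)$ has length one. In that case, let $z\in M$ generate the quotient. The only neighbor containing $M$ is $O_Ez+\{y\in\Lambda\mid(y,z)\in O_E\}$, so both sides are $1$.

Now assume that $M\subset\Lambda$, and let $k$ be the length of $(p^{-1}M\cap\Lambda)/M$. The image of $M$ in $\Lambda/p\Lambda$ has dimension $r-k$, and its form has rank $r-t(M)$. Its orthogonal complement has dimension $m+k$ and radical of dimension $t(M)-k$. Therefore the left side is
\[
\frac{q^{2m+2k}+(q-1)(-q)^{m+t(M)}-q}{q^2-1}.
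\]
The lattice $\Lambda$ contains all $(q^{2r}-1)/(q^2-1)$ lattices $M_-$ and exactly $(q^{2k}-1)/(q^2-1)$ lattices $M_+$. So the right side has the same value.
\end{proof}

By Lemma \ref{lem:eichler} and M\"obius inversion, the number of neighbors $\Lambda'$ of $\Lambda$ with $\Lambda'\cap U=L'$ depends only on $L=\Lambda\cap U$ and $L'$. We denote it by $N(L,L')$. For a function $h$ on $\CR$, we put
\[
(\Delta h)(L)=\sum_{L'}N(L,L')h(L')-Nh(L).
\]
Two neighbors are exchanged by an isometry of $V$, so \eqref{eq:vol} implies
\begin{equation}\label{eq:sym}
\mu^*(L)N(L,L')=\mu^*(L')N(L',L).
\end{equation}

\begin{proposition}\label{prop:analytic}
Define a function $g$ on $\CR$ by $\sum_{L'\supset L}\mu^*(L')g(L')=\nu(L)$. Then $\Delta g$ is constant, and $g-\frac12\val$ is bounded.
\end{proposition}

\begin{proof}
Integrating Lemma \ref{lem:eichler} over all embeddings of $U$, we get $T_m\mu=N\mu$. For $y>0$, put $\psi_y(L)=y^{\val(L)/2}\Den((-1)^my^{-1},L)$ on $\CR$, and extend it by zero. Since $\val(M_\pm)=\val(M)\mp2$, the identity $T_m\mu=N\mu$ is the case $y=q^m$ of
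\begin{multline*}
\sum_{M_-}\psi_y(M_-)+\sum_{M_+}\psi_y(M_+)+(-1)^m\frac{(-q)^{t(M)}-(-q)^r}{q+1}\psi_y(M)\\
=\frac{q^{2r}-1}{q^2-1}(y+y^{-1})\psi_y(M).
\end{multline*}
Replacing $n$ by $n+2j$, we obtain this for $y=q^{m+2j}$ and all $j\ge0$. Hence it holds for all $y$. We apply $y\frac d{dy}$ at $y=q^m$, and find $T_m\nu=N\nu+\kappa\mu$ with a constant $\kappa$. By \eqref{eq:sym} and Lemma \ref{lem:eichler},
\[
\sum_{L\supset M}\mu^*(L)(\Delta g)(L)=(T_m\nu)(M)-N\nu(M)=\kappa\sum_{L\supset M}\mu^*(L)
\]
for all $M\in\CR$. Thus $\Delta g=\kappa$.

For the second statement, \eqref{eq:CY} gives
\[
\nu(L)=\sum_{L'\supset L}\mu^*(L')\Bigl(\tfrac12\val(L')-\frac{\partial\Fm}{\Fm}(t(L');X_0)\Bigr)-R(L),
\]
where $R(L)=\sum_{L'\supset L}l(L'/L)\mu^*(L')$. There are $O(q^{2(r-1)k})$ overlattices of colength $k$, and each has $\mu^*(L')=O(q^{-2mk}\mu^*(L))$. Since $r\le m$, we get $R(L)=O(\mu^*(L))$. M\"obius inversion at $L$ involves only the lattices between $L$ and $p^{-1}L$, with bounded coefficients. So the inverse transform of $R$ is also $O(\mu^*)$. Finally, $(\partial\Fm/\Fm)(t(L');X_0)$ takes finitely many values. This proves the proposition.
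\end{proof}

\subsection{Uniqueness}

Let $\CB$ be the space of complete flags of isotropic subspaces of $V$. For a self-dual lattice $\Lambda$, let $\rho_\Lambda$ be the $\rU(\Lambda)$-invariant probability measure on $\CB$.

\begin{lemma}\label{lem:poisson}
Let $u$ be a bounded real function on self-dual lattices such that $\sum_{\Lambda'\sim\Lambda}u(\Lambda')=Nu(\Lambda)$. Then $u(\Lambda)=\int_\CB\Psi\,d\rho_\Lambda$ for some $\Psi\in L^\infty(\CB)$ which is invariant under every isometry that preserves $u$.
\end{lemma}

\begin{proof}
Put $G=\rU(V)$ and $K=\rU(\Lambda_0)$, and regard $u$ as a function on $G/K$. For $a\in G$, let $(P_au)(h)=\int_Ku(hka)\,dk$. We claim that $P_au=u$.

The spherical Hecke algebra is commutative, so $w=P_au-u$ is again bounded and harmonic. Suppose that $C=\sup w>0$, and choose $h_j$ with $w(h_j)\to C$. By harmonicity, $w$ tends to $C$ uniformly on balls of any fixed radius around $h_j$. Hence
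\[
(P_a^Ju-u)(h_j)=\sum_{i<J}(P_a^iw)(h_j)\to JC
\]
for every $J$, which contradicts the boundedness of $u$. The same argument applies to $-w$, and the claim follows.

Write $\CB=G/B$, where $B$ contains a maximal split torus adapted to $\Lambda_0$. Average the functions $h\mapsto u(ha)$ over larger and larger boxes of cocharacters $a$ which go deep into the chamber where $a^{-1}(\cdot)a$ contracts the unipotent radical of $B$. Let $\Psi$ be a weak-$*$ limit of these averages in $L^\infty(G)$. It is right invariant under the maximal torus by the averaging. It is right invariant under each unipotent $v\in B$, because $a^{-1}va$ eventually lies in $K$. By the claim, $\int_K\Psi(hk)\,dk=u(h)$. Left invariance of $u$ passes to $\Psi$.
\end{proof}

\begin{proposition}\label{prop:unique}
Let $u$ be a bounded $\rU(U)$-invariant real function on $\CR$ such that $\Delta u$ is constant.
\begin{enumerate}
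\item If $r=1$, then $u$ is constant.
\item If $r\ge2$ and $u(L)=0$ whenever $t(L)<r$, then $u=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Iterating the averaging operator $1+\Delta/N$ shows that $\Delta u=0$. So Lemma \ref{lem:poisson} applies to $\Lambda\mapsto u(\Lambda\cap U)$. It gives a function $\Psi$ which is invariant under $H=\rU(U)\times\rU(U^\perp)$.

Let $\CB^\circ$ be the set of flags whose first $r$ members project to a complete flag of nondegenerate subspaces of $U$. It is open and has full measure. Such a flag splits $U$ into orthogonal lines $U_1,\dots,U_r$. Let $\varepsilon_i\in\BZ/2$ be the parity of the valuation of the norms in $U_i$. The sum $\sum_i\varepsilon_i$ is determined by $U$.

The later members of the flag are obtained by adding vectors of $U^\perp$. So, by Witt's theorem, $H$ acts transitively on the flags with a given $\varepsilon=(\varepsilon_i)$. These orbits are open. Hence we may take $\Psi$ to be a function $\Psi(\varepsilon)$. For $r=1$ there is only one orbit, which proves (1).

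For (2), fix $\varepsilon$ and a corresponding decomposition of $U$. Since $2r\le n$, there are mutually orthogonal hyperbolic planes $V_i\supset U_i$ in $V$. Let $y_i,y_i'$ be a hyperbolic basis of $V_i$. Fix $k<r$, let $V'=(V_1+\dots+V_k)^\perp$, and let $\Lambda'\subset V'$ be self-dual. Put
\[
\Lambda=\sum_{i\le k}(O_Ey_i+O_Ey_i')+\Lambda'.
\]
Let $a$ act on $y_i$ by $p^{-(k+1-i)}$ and on $y_i'$ by $p^{k+1-i}$ for $i\le k$, and trivially on $V'$.

For almost every flag $\beta$, the flags $a^j\beta$ converge to a flag which begins with $y_1,\dots,y_k$ and continues with a flag $\beta'$ in $V'$. The group $\rU(\Lambda')$ commutes with $a$ and preserves $\rho_\Lambda$, so $\beta'$ has distribution $\rho_{\Lambda'}$. In particular, the limit lies in $\CB^\circ$ almost surely. By dominated convergence,
\begin{equation}\label{eq:limit}
\lim_{j\to\infty}u(a^j\Lambda\cap U)=\int\Psi(\varepsilon_1,\dots,\varepsilon_k,\varepsilon(\beta'))\,d\rho_{\Lambda'}(\beta').
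\end{equation}
If $U\cap V'$ has a vector of norm $1$, then we can choose $\Lambda'$ to contain it. The left side of \eqref{eq:limit} is then zero by assumption.

If $\varepsilon_r=0$, we take $k=r-1$ and get $\Psi(\varepsilon)=0$. If $\varepsilon_r=1$, we take $k=r-2$; the plane $U\cap V'$ always has a vector of norm $1$. The right side of \eqref{eq:limit} is a combination of $\Psi(\varepsilon)$ and $\Psi(\varepsilon_1,\dots,\varepsilon_{r-2},\varepsilon_{r-1}+1,0)$. The coefficients are positive, because $\rho_{\Lambda'}$ has full support. The second value is zero by the previous case, so $\Psi(\varepsilon)=0$.
\end{proof}

\section{Conductors of special cycles}

In this section, we first compute one example. We then show that conductors have the two properties in Proposition \ref{prop:analytic}, and deduce the theorem.

\subsection{The adjoint section and the case of valuation one}

Let $P\subset\CZ(L)$ be a reduced closed subscheme, flat over $W$, of pure dimension $m$. For $1\le i\le r$, consider the map $\CF\to\CO^i$ given by the first $i$ coordinates of $x^*$. Let $\widetilde P$ be the normalization of the blow-up of $P$ in the product of the ideals of maximal minors of these maps.

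On $\widetilde P$, the image $\CQ_i$ of $\CF\to\CO^i$ is locally free of rank $i$. The kernel of $\CQ_i\to\CQ_{i-1}$ is $\CO(-D_i)$ for an effective vertical Cartier divisor $D_i$.

\begin{lemma}\label{lem:adjoint}
We have
\[
b_L(P)=\val(L)\deg P+\int_{\widetilde P}\Bigl(1-\prod_{i=1}^r(1-D_i)^{-1}\Bigr)c(\CF).
\]
Here each term contains some $D_i$, and the integral is its degree on the special fiber.
\end{lemma}

\begin{proof}
Let $\CN$ be the kernel of $\CF\to\CQ_r$. It is a vector bundle of rank $m-1$ with $c(\CN)=c(\CF)\prod_i(1-D_i)^{-1}$. The composite $\CO^r\to\CQ_r\to\CO^r$ is the hermitian matrix of $L$. Hence the total localized class of $[\CO^r\to\CQ_r]$ is
\[
(1+\val(L)[s])\prod_i(1-D_i)=\val(L)[s]+\prod_i(1-D_i).
\]
Now apply the Whitney formula to $\CN\to[\CO^r\to\CF]\to[\CO^r\to\CQ_r]$.
\end{proof}

\begin{proposition}\label{prop:toy}
If $r=1$ and $\val(L)=1$, then
\[
\cond(\CZ(L))=\frac{(-q)^m}{(-q)^m-1}\deg\CZ(L).
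\]
\end{proposition}

\begin{proof}
Here $\CF$ has rank $m$. Let $I$ and $I^*$ be the ideals of the zero schemes of $x$ and $x^*$ in $\CZ(L)$. Since $x^*x$ is $p$ times a unit, we have $p\in II^*$.

We first work modulo $p$. Write $H_\varphi=H_1^{\dR}(A)_\varphi$, and let $x_\varphi\in H_\varphi$ be the section given by $x$. Let $\sigma$ be the Frobenius, acting on embeddings. For $\varphi\ne\tau,\bar\tau$, either Frobenius or Verschiebung identifies $H_\varphi^{(p)}$ with $H_{\sigma\varphi}$, and the same operator does so for $A_0$. Therefore $x_\varphi^{(p)}$ corresponds to a unit multiple of $x_{\sigma\varphi}$.

At $\bar\tau$, Frobenius is an isomorphism for $A_0$, and for $A$ it embeds $\Lie(A)_{\bar\tau}^{(p)}$ in $H_{\sigma\bar\tau}$ as a subbundle. The polarization identifies $\Lie(A)_{\bar\tau}$ with $\CF^\vee$, and the image of $x_{\bar\tau}$ with $x^*$. Passing from $\bar\tau$ to $\tau$ in $[F:\BQ_p]$ steps, we find
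\[
I=(p,z_1^q,\dots,z_m^q),
\]
where $z_1,\dots,z_m$ are local coordinates of $x^*$. Since $p\in II^*$, Nakayama's lemma gives $I=(z_1^q,\dots,z_m^q)$ near the zero scheme.

Next we show that the zero scheme of $x^*$ is finite. On it, $x_{\bar\tau}$ lies in the Hodge filtration of $H_{\bar\tau}$, which is a line bundle. If $x_{\bar\tau}$ vanished at a point, then all $x_\varphi$ would vanish there. The homomorphism would then be divisible by $p$, contradicting $\val(L)=1$. So the Hodge filtration is generated by the horizontal section $x_{\bar\tau}$. By Kodaira--Spencer, the zero scheme has no nonzero tangent vectors.

Let $\lambda$ be its length. Since $\CZ(L)$ is Cohen--Macaulay of dimension $m$, the $z_i$ form a regular sequence. Hence $\cond(\CZ(L))$ is the length of $\CO/I$, which is $q^m\lambda$. On the other hand, the integral in Lemma \ref{lem:adjoint} is $-D_1^m=(-1)^m\lambda$. Therefore $q^m\lambda=\deg\CZ(L)+(-1)^m\lambda$, and the proposition follows.
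\end{proof}

\subsection{Hecke correspondences and growth}

In this subsection, we assume that $r\le m$. Then every $\CZ(L)$ is flat. We define
\[
f(L)=b(\CP(L))/\deg\CP(L),\qquad L\in\CR.
\]

\begin{lemma}\label{lem:inv}
The function $f$ does not depend on $K^p$ or $\Xi$, and it is $\rU(U)$-invariant.
\end{lemma}

\begin{proof}
Changing $K^p$ gives finite \'etale covers, so $\vol(K^p)\,b(\CP(L))$ does not depend on $K^p$. As a function of $\Xi$, it is additive and invariant under $\rU(\bV)(\BA_f^p)$. This group acts transitively on the embeddings, so the function is a multiple of the invariant measure of $\Xi$. The same holds for the degree. This proves the first statement.

An isometry $\gamma$ of $\bU$ identifies the cycles attached to $(L,\Xi)$ and $(\gamma L,\Xi\gamma^{-1})$. Hence $f(\gamma L)=f(L)$. These isometries are dense in $\rU(U)$ by weak approximation.
\end{proof}

\begin{proposition}\label{prop:hecke}
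The function $\Delta f$ is constant.
\end{proposition}

\begin{proof}
Consider the proper $W$-scheme of pairs $A_1,A_2\in\CS$ with an $O_{\bE}$-linear quasi-isogeny $\xi:A_1\to A_2$ which preserves polarizations and level structures, and such that $p\xi$ is $p$-integral. Let $\CH$ be the closure of the part of its generic fiber where the two self-dual lattices are neighbors. The projections $\pi_1,\pi_2:\CH\to\CS$ are proper, and they are finite \'etale of degree $N$ on the generic fiber.

The map $p\xi:\pi_1^*\CF\to\pi_2^*\CF$ is an isomorphism on the generic fiber. Put
\[
\theta=\sum_{j=1}^mc_{m-j}(\pi_1^*\CF)\,c_j^{\loc}([\pi_1^*\CF\to\pi_2^*\CF]).
\]
Then $\pi_{1*}(\theta\cap[\CH])$ is a cycle class of codimension $m-1$ on $\CS_s$. Its formation commutes with change of $K^p$ and with the action of $\rU(\bV)(\BA_f^p)$.

By smooth proper base change, this class gives a $\rU(\bV)(\BA_f^p)$-invariant class in the cohomology of the complex Shimura tower. By strong approximation, the harmonic form representing it is an invariant form on the ball, the same on every component. So the class is $\kappa\,c_1(\omega)^{m-1}$ for a constant $\kappa$.

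Let $P=\CP(L)$. Since $\CS$ is smooth over $W$, the refined Gysin map of its diagonal takes $[P\times_W\CH]$ to a class
\[
\gamma\in\mathrm{CH}_m(P\times_{\CS,\pi_1}\CH).
\]
Bivariant classes commute with Gysin maps, flat pullback and proper pushforward. Therefore
\[
\deg(\theta\cap\gamma)=[P_s]\cdot\pi_{1*}(\theta\cap[\CH])=\kappa\deg P.
\]

The pushforward of $\gamma$ to $P$ is $N[P]$. The embedding $\xi\circ x$ defines a proper map from $P\times_\CS\CH$ to $\CZ(pL)$. Let $\gamma'$ be the pushforward of $\gamma$ under this map. By Lemma \ref{lem:flat}, $\CZ(pL)$ has no vertical subvariety of dimension $m$. So $\gamma'$ is determined by its generic fiber, and
\[
\gamma'=\sum_{L'}N(L',L)[\CP(L')].
\]
The map $\CO^r\to\pi_2^*\CF$ attached to $pL$ is the composite of $x$ and $p\xi$. The Whitney formula gives $b_{pL}(\gamma')=Nb_L(P)+\kappa\deg P$, that is,
\[
b(\gamma')=Nb(P)+(\kappa-rN)\deg P.
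\]
We divide by $\deg P$ and use \eqref{eq:deg} and \eqref{eq:sym}. This gives $(\Delta f)(L)=\kappa-rN$.
\end{proof}

\begin{proposition}\label{prop:growth}
The function $f-\frac12\val$ is bounded.
\end{proposition}

\begin{proof}
Let $P=\CP(L)$. We must show that the integral in Lemma \ref{lem:adjoint} is $O(\deg P)$, uniformly in $L$.

Let $C$ be a completed algebraic closure of $W[1/p]$. The Hodge--Tate map from $T_pA_0\otimes O_C$ to the Hodge filtration of $H_1^{\dR}(A_0)\otimes O_C$ is surjective after inverting $p$ \cite{Tat}. Let $p^c$ kill its cokernel.

At an $O_C$-point of $P$, the lattice $x(L)$ is saturated in a self-dual lattice. Hence the adjoint homomorphism $A\to A_0^r$ is surjective on $p$-adic Tate modules. By functoriality of the Hodge--Tate map, $p^c$ kills the cokernel of $x^*:\CF\to\CO^r$ at this point. Put $E_i=D_1+\dots+D_i$. Since $\widetilde P$ is normal and flat over $W$, we obtain
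\begin{equation}\label{eq:bound}
0\le E_i\le cr[s].
\end{equation}

Choose a very ample line bundle $\CM$ on $\CS$ such that $\CF\otimes\CM$ is globally generated. Then $\CM^{i}(-E_i)=\det(\CQ_i\otimes\CM)$ is globally generated. So the integral is a linear combination, with coefficients independent of $L$, of numbers $E_i\cdot\Theta$. Here $\Theta$ is a monomial of degree $m-1$ in the Chern classes of the globally generated bundles $\CM$, $\CM^j(-E_j)$ and $\CF\otimes\CM$.

Such a monomial is nonnegative on effective cycles. By \eqref{eq:bound},
\[
0\le E_i\cdot\Theta\le cr\int_{P_\eta}\Theta.
\]
On the generic fiber, $\Theta$ is a fixed polynomial in $c_1(\CM)$ and $c_1(\omega)$. Since $\omega$ is ample there, the last integral is $O(\deg P)$.
\end{proof}

\subsection{The conductor formula}

\begin{theorem}\label{thm:main}
Let $1\le r<n$ and $t(L)\le m$. Then
\begin{equation}\label{eq:main}
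\cond(\CZ(L))=\deg\CZ(L)\cdot\frac{\partial\Den}{\Den}((-q)^m,L).
\end{equation}
Equivalently, the two formulas of Theorem \ref{thm:intro} hold.
\end{theorem}

\begin{proof}
By \eqref{eq:FE}, the logarithmic derivative in \eqref{eq:main} is
\[
\val(L)-\frac{\partial\Den}{\Den}(X_0,L).
\]
Together with \eqref{eq:CY} and \eqref{eq:deg}, this gives the equivalence with Theorem \ref{thm:intro}. By \eqref{eq:condb}, it also shows that \eqref{eq:main} is equivalent to
\begin{equation}\label{eq:bnu}
b(\CZ(L))=\delta\nu(L).
\end{equation}
We use induction on $r$, for all $\bV$ at once.

First, assume that $t(L)<r$. If $r=1$, then $\CZ(L)$ is smooth and $\Den(X,L)=1$, so both sides of \eqref{eq:main} are zero. If $r\ge2$, choose $e\in L\cap\bU$ whose norm is a $p$-adic unit, and write $L=O_Ee\oplus L_1$ with $L_1\perp e$. The homomorphism $x(e)$ splits off a factor $A_0$ of $A$, up to isogeny prime to $p$. Hence $\CZ(L)$ is a disjoint union of special cycles $\CZ(L_1)$ for the hermitian space $e^\perp\subset\bV$, with the same $m$ and the same $\omega$. Also, $\Den(X,L)=\Den(X,L_1)$ by \eqref{eq:CY}. So \eqref{eq:main} holds by induction.

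Now assume that $t(L)=r$. Then $r\le m$, and we may put $u=f-g$. By \eqref{eq:prim} and \eqref{eq:deg},
\begin{equation}\label{eq:u}
b(\CZ(M))-\delta\nu(M)=\delta\sum_{L'\supset M}\mu^*(L')u(L')\qquad\text{for all }M\in\CR.
\end{equation}
It suffices to show that $u=0$. By Lemma \ref{lem:inv} and Propositions \ref{prop:analytic}, \ref{prop:hecke} and \ref{prop:growth}, the function $u$ is bounded and $\rU(U)$-invariant, and $\Delta u$ is constant.

If $r=1$, then $u$ is constant by Proposition \ref{prop:unique}(1). The maximal integral lattice $M\subset U$ has valuation $0$ or $1$. We have already proved \eqref{eq:bnu} for valuation $0$. For valuation $1$ we have $\Den(X,M)=1-X$, and \eqref{eq:bnu} is Proposition \ref{prop:toy}. So $u(M)=0$ by \eqref{eq:u}.

If $r\ge2$, then \eqref{eq:u} vanishes whenever $t(M)<r$. This condition passes to integral overlattices, so $u(M)=0$ for all such $M$. Proposition \ref{prop:unique}(2) gives $u=0$. This completes the proof.
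\end{proof}

\begin{corollary}\label{cor:diff}
Let $r=1$ and $a=\val(L)\ge2$. Then the conductor of $\CP_a=\CP(L)$ is given by the formula of Corollary \ref{cor:intro}.
\end{corollary}

\begin{proof}
Put $\CZ_a=\CZ(L)$ and $\CZ_{a-2}=\CZ(p^{-1}L)$. Since $\Den(X,L)=\sum_{i=0}^a(-X)^i$, we have
\[
\deg\CZ_a=\delta\sum_{i=0}^a\epsilon^{a-i}Q^i,\qquad\cond(\CZ_a)=\delta\sum_{i=0}^ai\,\epsilon^{a-i}Q^i.
\]
Let $h$ be a local equation of $\CZ_{a-2}$. The obstruction to lifting is additive, so $\CZ_a$ is defined by $ph$ modulo $h^2$. Hence the Cartier divisor $D=\CZ_{a-2}\cap\CP_a$ of $\CP_a$ is the special fiber of $\CZ_{a-2}$, and $\CO(-D)|_D\simeq\omega$.

The conormal sheaf of $\CP_a$ is $\omega(D)$, so $\Omega^1_{\CP_a/W}\simeq[\CO(D)\to\CF]\otimes\omega$. By the Whitney formula,
\[
b_L(\CP_a)=\cond(\CP_a)+\int_D\frac{c(\CF)}{1+D}=\cond(\CP_a)+(n-1)\deg\CZ_{a-2}.
\]
Also, $\cond(\CZ_a)=b_L(\CP_a)+\cond(\CZ_{a-2})+\deg\CZ_{a-2}$. Therefore
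\[
\cond(\CP_a)=\cond(\CZ_a)-\cond(\CZ_{a-2})-n\deg\CZ_{a-2},
\]
which is the required formula.
\end{proof}

\begin{remark}
When $n=2$, the scheme $\CP_a$ is a disjoint union of quasi-canonical liftings of level $a$ \cite[Section 8]{KR1}. Each is the spectrum of the ring of integers of a local ring class field of degree $e_a=q^{a-1}(q+1)$. With $e_0=1$, the conductor--discriminant formula gives the valuation of its discriminant as
\[
\sum_{j=0}^{a-1}(e_a-e_j)=aq^a+(a-1)q^{a-1}-2\,\frac{q^{a-1}-1}{q-1}.
\]
This agrees with Corollary \ref{cor:diff}. When $n=3$, Bloch's theorem \eqref{eq:bloch} shows that the corollary computes the Artin conductors of these models of Shimura curves for all $a\ge2$.
\end{remark}

\begin{remark}\label{rem:derived}
If $t(L)>m$, then $\CZ(L)$ can have vertical components. This already happens for $n=3$ and the hermitian matrix $p1_2$. One can still define a conductor by applying $b_L$ to the derived fundamental class. For $m=0$, this is the arithmetic intersection number, and the theorem of Li and Zhang \cite{LZ} says that it is $-(\partial\Den)(1,L)$ times a mass. That is the first formula of Theorem \ref{thm:intro} with $m=0$. We expect the same formula for $0<m<t(L)$. Our argument does not prove it, because Proposition \ref{prop:hecke} uses the absence of vertical components.
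\end{remark}

\end{document}
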